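\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tcolorbox}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{observation}{Observation}

\newcommand{\eps}{\epsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Split}{\textnormal{\textsc{Split}}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cost}{cost}

\title{\bf A Polynomial-Time Approximation Scheme for\\ Fair Sum-of-Radii Clustering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In $(t,k)$-fair sum-of-radii clustering, red and blue points of a metric space are to be split into at most $k$ clusters of minimum total radius, so that in no cluster does one color outnumber the other by more than a factor of $t$. Bagheri Nezhad, Bandyapadhyay, and Chen~\cite{BBC} gave a polynomial-time $(144+\eps)$-approximation. Later work reached the factor $2+\eps$ in time exponential in $k$~\cite{Gad,GGY}. We give a randomized $(1+\eps)$-approximation that runs in $n^{O(1/\eps)}$ time in every metric and for every $k$. It extends to any constant number of colors. With a single color it is an approximation scheme for unconstrained sum-of-radii, where the best polynomial-time factor was $3+\eps$. For an unbounded number of colors, and indeed for every mergeable constraint, we obtain a randomized polynomial-time $(4/3+\eps)$-approximation. This improves the factor $180+\eps$ known for balanced clustering, and we show that beating $4/3$ for all mergeable constraints is NP-hard. Our main tool is a random family of polynomially many point sets that contains a hierarchical decomposition in which each set is crossed by only $O(1/\eps)$ clusters of a near-optimal solution.
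\end{abstract}

\section{Introduction}

Let $P$ be a set of $n$ points in a metric space and let $k$ be a positive integer. The \emph{sum-of-radii} problem asks for a partition of $P$ into at most $k$ clusters whose radii have the smallest possible sum. Unlike $k$-center, which sees only the largest radius, this objective rewards a solution for keeping each of its clusters tight.

Charikar and Panigrahy~\cite{CP} gave a $3.504$-approximation for the problem. The factor was lowered to $3.389$ by Friggstad and Jamshidian~\cite{FJ} and to $3+\eps$ by Buchem et al.~\cite{BERW}. Gibson et al.~\cite{GKKPV} proved that the problem is NP-hard, and also that it has a randomized approximation scheme running in quasi-polynomial time. Banerjee et al.~\cite{BBGH} improved the running time of that approach, but it remains super-polynomial in general metrics. Recently, Grandoni, Gupta, and Yadav~\cite{GGY} found an approximation scheme that is fixed-parameter tractable (FPT) in $k$. Whether there is a polynomial-time approximation scheme (PTAS) has remained open.

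Our focus is on fair versions of the problem. In the \emph{$(t,k)$-fair} model of Chierichetti et al.~\cite{CKLV}, the points are red or blue, and the ratio of the two colors in each cluster must lie in $[1/t,t]$. In \emph{balanced} clustering there are $\ell$ groups, and each cluster must take equally many points from all of them. In \emph{fair representational} clustering~\cite{Bera,Bercea}, each group comes with a lower and an upper bound on its share of every cluster. All of these constraints are \emph{mergeable}~\cite{AS,Carta}: the union of two disjoint feasible clusters is feasible.

Carta et al.~\cite{Carta} gave an FPT $(6+\eps)$-approximation for sum-of-radii under mergeable constraints. This was improved to $4+\eps$ by Bandyapadhyay and Chen~\cite{BC}, to $8/3+\eps$ by Gadekar~\cite{Gad}, who also obtained $2+\eps$ for fairness constraints, and to $2+\eps$ in general by Grandoni et al.~\cite{GGY}. Much less is known in polynomial time. Bagheri Nezhad, Bandyapadhyay, and Chen~\cite{BBC} proved the first constant factors: $144+\eps$ for $(t,k)$-fair clustering with integer $t$, and $180+\eps$ for balanced clustering. To our knowledge these bounds have not been improved. They asked for small constants, and left open the cases of non-integer $t$ and of representational fairness. This leads to two questions.

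\begin{tcolorbox}
\textbf{Question 1:} Is there a PTAS for $(t,k)$-fair sum-of-radii?
\end{tcolorbox}
\begin{tcolorbox}
\textbf{Question 2:} What is the best factor achievable in polynomial time for sum-of-radii under an arbitrary mergeable constraint?
\end{tcolorbox}

\begin{table}[t]
\centering
\caption{Approximation factors for sum-of-radii in general metrics. ``Poly'' means polynomial time for fixed $\eps$. The algorithms in the last column are randomized.}
\label{tab:summary}
\smallskip
\begin{tabular}{|l|c|c|c|}
\hline
\textbf{Constraint} & \textbf{Earlier, Poly} & \textbf{Earlier, FPT} & \textbf{This work, Poly}\\
\hline
$(t,k)$-fair & $144+\eps$ \cite{BBC} & $2+\eps$ \cite{Gad,GGY} & $1+\eps$\\
Balanced, constant $\ell$ & $180+\eps$ \cite{BBC} & $2+\eps$ \cite{Gad,GGY} & $1+\eps$\\
Representational, constant $\ell$ & -- & $2+\eps$ \cite{Gad,GGY} & $1+\eps$\\
Unconstrained & $3+\eps$ \cite{BERW} & $1+\eps$ \cite{GGY} & $1+\eps$\\
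\hline
Balanced, arbitrary $\ell$ & $180+\eps$ \cite{BBC} & $2+\eps$ \cite{Gad,GGY} & $4/3+\eps$\\
Any mergeable constraint & -- & $2+\eps$ \cite{GGY} & $4/3+\eps$ (tight)\\
\hline
\end{tabular}
\end{table}

\subsection{Our Contributions and Techniques}

We answer both questions for randomized algorithms; see Table~\ref{tab:summary}. Our algorithms always return a clustering that satisfies the constraint exactly and has at most $k$ clusters. The cost bound holds with probability at least $1/2$, which repetition raises to $1-2^{-n}$.

\begin{theorem}\label{thm:ptas}
For every $\eps\in(0,1)$ there is a randomized $(1+\eps)$-approximation for $(t,k)$-fair sum-of-radii with running time $n^{O(1/\eps)}$. Here $t\ge1$ need not be an integer. More generally, let $P$ be partitioned into $\ell\ge 1$ groups. The same guarantee is achieved in time $n^{O(\ell/\eps)}$ under any mergeable constraint that depends only on how many points of each group a cluster contains.
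\end{theorem}

The case $\ell=1$ includes unconstrained sum-of-radii, as well as a uniform lower bound on the cluster sizes. Our second theorem makes no assumption on the groups.

\begin{theorem}\label{thm:merge}
For every $\eps\in(0,1)$ there is a randomized $(4/3+\eps)$-approximation with running time $n^{O(1/\eps^3)}$ for sum-of-radii under any mergeable constraint that can be tested in polynomial time. In particular, this holds for balanced and for fair representational clustering with any number of groups.
\end{theorem}

\begin{theorem}\label{thm:hard}
It is NP-hard to approximate sum-of-radii under mergeable constraints within any factor smaller than $4/3$. This holds already for $k=2$ and fair representational clustering with overlapping groups.
\end{theorem}

\noindent\textbf{Our approach.}
The algorithm of~\cite{BBC} forms small fair units and then clusters them without constraints. We follow instead the divide-and-conquer route of Gibson et al.~\cite{GKKPV}. Their starting point is that the optimal clusters inside a set $V$ have total radius at most $\diam(V)$, so that a random cut splits few of them. This fact survives under mergeable constraints. Banerjee et al.~\cite{BBGH} developed the route further, using families of hierarchical partitions whose cells have short descriptions and meet few balls of a sparse solution. These two papers are the closest to ours in technique. To reach polynomial time in general metrics, we need polynomially many subproblems, each crossed by only a \emph{constant} number of clusters. There are three obstacles.

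\smallskip\noindent\textbf{Large clusters.}
Many large clusters may meet one small set. We let each cluster absorb the smaller clusters lying in a thin, well-chosen neighborhood. This costs a factor $1+O(\eps)$, and afterwards every set meets only $O(1/\eps)$ clusters of diameter larger than its own (Lemma~\ref{lem:sparse}).

\smallskip\noindent\textbf{Logarithmic loss in random partitions.}
A random partition of a general metric into pieces of half the diameter may split $\Theta(\log n)$ clusters in expectation. We rely on an unlikely outcome instead. Suppose that the most populated small ball holds about a $1/g$ fraction of the current set. We carve out $O(g^2)$ balls with geometrically distributed radii, and show that with probability $g^{-O(1)}$ they split only $O(1)$ clusters altogether (Lemma~\ref{lem:trial}). We can afford $g^{O(1)}$ attempts, because a potential whose initial value is polynomial drops by a factor of $g$ in every recursive call.

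\smallskip\noindent\textbf{Accumulation over scales.}
Clusters split at $\Theta(\log n)$ different scales could all cross the same subproblem. In the analysis, we require every cut that splits a new cluster to keep away from a fixed point of each cluster that already crosses the current set. Then only a bounded number of scales contribute to any subproblem (Lemma~\ref{lem:cross}).

\smallskip
A dynamic program that records a ball and the color counts of each crossing cluster now gives Theorem~\ref{thm:ptas}. For a general mergeable constraint, counts do not suffice and the crossing clusters must be known exactly. We show that, at the price of a factor $4/3$, every cluster can be taken to be the union of two balls (Lemma~\ref{lem:two}). This leads to Theorem~\ref{thm:merge}.

\subsection{Related Work}

Several ingredients of our decomposition have well-known ancestors. Ball carving with geometric or exponential radii goes back to Linial and Saks~\cite{LS} and Bartal~\cite{Bartal}. Growth ratios that telescope over the scales appear in~\cite{FRT,ABN}, and Mendel and Naor~\cite{MN} proved padding probabilities that are inverse polynomial in such a ratio. Letting a dynamic program choose among several random radii in a sparse instance is an idea of Bartal, Gottlieb, and Krauthgamer~\cite{BGK}. Repeating recursive calls to boost the success probability is in the spirit of Karger and Stein~\cite{KS}. Cuts that avoid the distance ranges of all optimal clusters are used in~\cite{GGY} for the sum of diameters. Merging intersecting balls in a geodesic space, as we do in Section~\ref{sec:merge}, is a classical device.

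For fair sum-of-radii in Euclidean space, an FPT approximation scheme was given by Drexler et al.~\cite{Drexler}. Fairness imposed on the set of centers is a different problem, for which see~\cite{Gad2}.

\paragraph{Organization.}
Section~\ref{sec:prelim} fixes notation and rounds the distances. Section~\ref{sec:ptas} proves Theorem~\ref{thm:ptas}, and Section~\ref{sec:merge} proves Theorems~\ref{thm:merge} and~\ref{thm:hard}. Open questions are collected in Section~\ref{sec:open}.

\section{Preliminaries}\label{sec:prelim}

The input is a metric $d$ on a set $P$ of $n\ge2$ points and an integer $1\le k\le n$. We allow distinct input points to be at distance zero. Running times omit a factor polynomial in the input length, and logarithms are to base $2$. For $x\in P$, let $B(x,\rho)=\{p\in P: d(x,p)\le\rho\}$. For nonempty $A\subseteq P$, let $d(p,A)=\min_{a\in A}d(p,a)$ and $B(A,\rho)=\{p\in P:d(p,A)\le\rho\}$. As in~\cite{BBC}, the \emph{radius} of $A$ is $r(A)=\min_{c\in P}\max_{a\in A}d(c,a)$. Thus $r(A)\le\diam(A)\le2r(A)$. We put $\diam(\emptyset)=0$.

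A \emph{constraint} declares some nonempty subsets of $P$ to be \emph{feasible}. Throughout, feasibility can be tested in polynomial time and the constraint is mergeable. A \emph{solution} is a partition $\cT$ of $P$ into at most $k$ feasible sets, called clusters. Its cost is $\cost(\cT)=\sum_{T\in\cT}r(T)$, and $\OPT$ is the minimum cost. Merging clusters of a solution gives a solution. Hence a solution exists if and only if $P$ is feasible, which we assume.

If $P$ is partitioned into groups $P_1,\dots,P_\ell$, the \emph{count vector} of $X\subseteq P$ is $(|X\cap P_i|)_{i=1}^{\ell}$. An \emph{$\ell$-group constraint} is one under which feasibility is determined by the count vector. For instance, $(t,k)$-fairness is the $2$-group constraint given by $|X\cap P_1|\le t|X\cap P_2|$ and $|X\cap P_2|\le t|X\cap P_1|$. It is mergeable because these inequalities add up over disjoint sets. The same reasoning applies to balanced and representational constraints.

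We may assume that $1/\eps$ is an integer and $\eps\le1/4$. We fix the parameters
\[
M=5n^2/\eps,\qquad \Phi=128nM,\qquad \sigma=1+88/\eps,\qquad K=2\sigma+2^{22}.
\]
An instance is \emph{normalized} if all distances between distinct points are integers in $[128n,\Phi]$. The following rounding is standard.

\begin{lemma}\label{lem:round}
Let $\alpha\le2$. An $\alpha$-approximation for normalized instances yields, with at most $n^2$ calls, an $\alpha(1+\eps)$-approximation for all instances, with the same success probability.
\end{lemma}

\begin{proof}
By mergeability, $\OPT=0$ if and only if the classes of points at mutual distance zero form a solution, and we test this first. Otherwise, let $R>0$ be the largest radius in an optimal solution, so that $R\le\OPT\le nR$. We try all positive distances as values of $R$ and keep the cheapest result.

Put $\delta=\eps R/n$ and $\hat d(p,q)=\min\{M,\,1+\lfloor d(p,q)/\delta\rfloor\}$ for $p\ne q$. Since $\lfloor a+b\rfloor\le\lfloor a\rfloor+\lfloor b\rfloor+1$, this is a metric, and $128n\cdot\hat d$ is normalized. We keep the same feasible sets. The optimum under $\hat d$ is at most $\OPT/\delta+n\le(1+\eps)\OPT/\delta\le2n^2/\eps$. So all radii in an $\alpha$-approximate solution under $\hat d$ are less than $M$. Whenever $\hat d(p,q)<M$, we have $d(p,q)\le\delta\hat d(p,q)$. The solution therefore costs at most $\alpha(1+\eps)\OPT$ under $d$.
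\end{proof}

In describing and analyzing our algorithms, we assume that the instance is normalized.

\section{The Algorithm for \texorpdfstring{$(t,k)$}{(t,k)}-Fair and Other Group Constraints}\label{sec:ptas}

This section proves Theorem~\ref{thm:ptas} for an arbitrary mergeable $\ell$-group constraint. We begin with the object that the algorithm searches for.

\begin{tcolorbox}
\textbf{Decompositions.} Let $\cT$ be a solution. A cluster $T\in\cT$ \emph{crosses} a set $V$ if $T\cap V\neq\emptyset$ and $T\not\subseteq V$. A \emph{$\cT$-decomposition} of a nonempty set $U$ is a binary tree of nonempty sets such that the root is $U$, the leaves are singletons, each internal node is the disjoint union of its two children, and each node is crossed by at most $K$ clusters of $\cT$.
\end{tcolorbox}

A \emph{region} is a pair $(U,\Delta)$, where $U\subseteq P$ and the \emph{scale} $\Delta\ge1$ is a power of two with $\diam(U)\le\Delta$. Let $\Delta_0$ be the least power of two that is at least $\Phi$. We write
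\[
N(U,\rho)=\max_{x\in P}|U\cap B(x,\rho)|.
\]
The next procedure takes a nonempty region and adds sets to a global family $\cF$. It looks only at the metric, and all of its random choices are independent.

\begin{tcolorbox}
\textbf{Procedure $\Split(U,\Delta)$.}

\textbf{1.} Add $U$ to $\cF$. If $|U|=1$, return. Otherwise, set
\[
h=\Delta/16,\qquad g=2|U|/N(U,h),\qquad \theta=4\lceil\log g\rceil/h .
\]

\textbf{2.} Choose centers $x_1,\dots,x_q$ greedily. As long as some ball $B(x,h)$, $x\in P$, contains more than $N(U,h)/g$ points of $U$ that lie in no earlier ball $B(x_i,h)$, take $x$ as the next center.

\smallskip
\textbf{3.} Perform $\lceil g^{4098}\rceil$ \emph{trials}. Each trial starts from $V_0=U$ and does the following.
\begin{itemize}
\item[(a)] For $i=1,\dots,q$, draw a radius $\rho_i$. Scan $h,h+1,\dots,2h-1$, stopping at each value with probability $\theta$. If the scan does not stop, choose $\rho_i$ uniformly from $\{2h,\dots,3h-1\}$. Put $U_i=V_{i-1}\cap B(x_i,\rho_i)$ and $V_i=V_{i-1}\setminus U_i$. Add $V_i$ to $\cF$ if it is nonempty.
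\item[(b)] Call $\Split$ $\lceil g^2\rceil$ times on each nonempty region among $(U_1,\Delta/2),\dots,(U_q,\Delta/2)$ and $(V_q,\Delta)$.
\end{itemize}
\end{tcolorbox}

The procedure is well defined. If $|U|\ge2$, then $\Delta\ge128n$, so $h\ge8n$ is a power of two. As $2\le g\le2n$ and $\lceil\log 2n\rceil\le n$, the number $\theta$ is a dyadic rational in $(0,1/2]$. Also, $\diam(U_i)\le6h\le\Delta/2$. Each center accounts for more than $N(U,h)/g$ new points of $U$, so
\begin{equation}\label{eq:q}
q<g|U|/N(U,h)=g^2/2,\qquad\text{and hence}\qquad q+1\le g^2 .
\end{equation}

\begin{tcolorbox}
\textbf{The Algorithm.}

\textbf{1.} Starting from $\cF=\emptyset$, run $\Split(P,\Delta_0)$.

\textbf{2.} Run the dynamic program of Lemma~\ref{lem:dp} on $\cF$ and return its solution.
\end{tcolorbox}

For the analysis, define the \emph{mass} of a solution $\cT$ in a set $V$ by
\[
\mu_\cT(V)=\sum_{T\in\cT:\;T\subseteq V}\diam(T).
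\]
We call $\cT$ \emph{reduced} if $\mu_\cT(V)\le2\diam(V)$ for all $V\subseteq P$. We call it \emph{sparse} if the following two conditions hold for all $V\subseteq P$.
\begin{itemize}
\item[(S1)] $\mu_\cT(V)\le4\diam(V)$.
\item[(S2)] If $\Delta>0$ and $\diam(V)\le\Delta$, then at most $\sigma$ clusters of diameter at least $\Delta$ meet $V$.
\end{itemize}

\begin{observation}\label{obs:reduced}
Every optimal solution is reduced.
\end{observation}

\begin{proof}
The clusters contained in $V$, if any, can be merged into one cluster of radius at most $\diam(V)$. By optimality their radii sum to at most $\diam(V)$, and so their diameters sum to at most $2\diam(V)$.
\end{proof}

The theorem rests on three lemmas, which are proved in the subsections below.

\begin{lemma}\label{lem:sparse}
For every reduced solution $\cA$ there is a sparse solution $\cT$ with $\cost(\cT)\le(1+2\eps)\cost(\cA)$.
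\end{lemma}

\begin{lemma}\label{lem:split}
$\Split(P,\Delta_0)$ always runs in $(n\Phi)^{O(1)}$ time. For any fixed sparse solution $\cT$, with probability at least $1/2$, the family $\cF$ contains all nodes of some $\cT$-decomposition of $P$.
\end{lemma}

\begin{lemma}\label{lem:dp}
Given a family $\cF$ and an $\ell$-group constraint, one can compute in time $|\cF|^{O(1)}n^{O(\ell K)}$ a solution whose cost is at most $\cost(\cT)$ for every solution $\cT$ such that $\cF$ contains all nodes of a $\cT$-decomposition of $P$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:ptas}]
Observation~\ref{obs:reduced} and Lemma~\ref{lem:sparse} give a sparse solution $\cT$ of cost at most $(1+2\eps)\OPT$. By Lemmas~\ref{lem:split} and~\ref{lem:dp}, with probability at least $1/2$ the output costs no more than $\cT$. Since $K=O(1/\eps)$ and $\Phi=O(n^3/\eps)$, the running time is $n^{O(\ell/\eps)}$. It remains to apply Lemma~\ref{lem:round} and rescale $\eps$.
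\end{proof}

Lemmas~\ref{lem:sparse} and~\ref{lem:split} hold for every mergeable constraint, and we use them again in Section~\ref{sec:merge}.

\subsection{Proof of Lemma~\ref{lem:sparse}}\label{sec:absorb}

Initially all clusters of $\cA$ are \emph{available}. We repeat the following round until none is. Take an available cluster $A$ of largest diameter $D$, and call it a \emph{leader}. For every other available cluster $C$, let $f(C)=\max_{p\in C}d(p,A)$. Say that $C$ is \emph{close at $s$} if
\[
s<f(C)\le s+4\diam(C).
\]

\begin{claim}
There is an $s_A\in[0,\eps D]$ at which at most $88/\eps$ clusters are close.
\end{claim}

\begin{proof}
If $D=0$, no cluster is close at $0$. Otherwise, draw $s$ uniformly from $[0,\eps D]$. A cluster $C$ is close at $s$ with probability at most $4\diam(C)/(\eps D)$. This probability is zero unless $C\subseteq B(A,5D)$, since $\diam(C)\le D$. The set $B(A,5D)$ has diameter at most $11D$, so the mass of $\cA$ in it is at most $22D$. The expected number of close clusters is thus at most $88/\eps$.
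\end{proof}

We say that the clusters close at $s_A$ are \emph{close to $A$}. Let $A^+$ be the union of all available clusters contained in $B(A,s_A)$, including $A$. We add $A^+$ to $\cT$ and make these clusters unavailable. This ends the round.

As $\cT$ is obtained from $\cA$ by merging, it is a solution. From $A\subseteq A^+\subseteq B(A,\eps D)$ we get
\begin{equation}\label{eq:grow}
r(A^+)\le r(A)+\eps D\le(1+2\eps)r(A),\qquad \diam(A^+)\le(1+2\eps)D\le2\diam(A).
\end{equation}
The first inequality gives the cost bound. The second gives $\mu_\cT(V)\le2\mu_\cA(V)\le4\diam(V)$, which is (S1).

For (S2), let $\diam(V)\le\Delta$, and consider the clusters of $\cT$ that have diameter at least $\Delta$ and meet $V$. Let $A^+$ be the one created first, and let $C^+$ be any other, with leader $C$. In the round of $A$, the cluster $C$ was available and was not absorbed, so $f(C)>s_A$. From any $p\in C$ we can walk to $C^+\cap V$, then to $A^+\cap V$, and then to $A$. Using~\eqref{eq:grow}, this gives
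\[
d(p,A)\le\diam(C^+)+\Delta+s_A\le2\diam(C^+)+s_A\le4\diam(C)+s_A .
\]
Hence $C$ is close to $A$. Counting $A^+$ as well, there are at most $1+88/\eps=\sigma$ such clusters. \qed

\subsection{Proof of Lemma~\ref{lem:split}}

\paragraph{Running time.}
Define the potential of a nonempty region by
\[
W(U,\Delta)=\Delta\cdot\prod_{j=0}^{4}N(U,\Delta/2^j)\ \ge\ 1 .
\]
The factor with $j=0$ equals $|U|$, and the factor with $j=4$ equals $N(U,h)$. Note that $N$ is nondecreasing in both arguments.

\begin{claim}\label{cl:potential}
Every region on which $\Split(U,\Delta)$ directly recurses has potential at most $W(U,\Delta)/g$.
\end{claim}

\begin{proof}
Since every $\rho_i\ge h$, the set $V_q$ avoids all balls $B(x_i,h)$. The stopping rule of Step~2 gives $N(V_q,h)\le N(U,h)/g$, which proves the claim for $(V_q,\Delta)$. For the other regions,
\[
\frac{W(U_i,\Delta/2)}{W(U,\Delta)}\le\frac12\cdot\frac{\prod_{j=1}^{5}N(U,\Delta/2^j)}{\prod_{j=0}^{4}N(U,\Delta/2^j)}
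=\frac{N(U,\Delta/32)}{2|U|}\le\frac{N(U,h)}{2|U|}=\frac1g .\qedhere
\]
\end{proof}

In particular, the recursion has finite depth. By~\eqref{eq:q}, a call makes at most $\lceil g^{4098}\rceil\cdot g^2\cdot\lceil g^2\rceil\le g^{4104}$ direct calls. By induction, a call of potential $W$ leads to at most $W^{4105}$ calls in total, itself included. Indeed, this is clear for singletons, and otherwise $W,g\ge2$ and
\[
1+g^{4104}(W/g)^{4105}=1+W^{4105}/g\le W^{4105}.
\]
We have $W(P,\Delta_0)\le2\Phi n^5$, and each call does $(n\Phi)^{O(1)}$ work of its own. This proves the time bound.

\paragraph{Good cuts.}
Fix a sparse solution $\cT$, write $\mu=\mu_\cT$, and fix a point $p_T$ in each $T\in\cT$. Let $(V,\Delta)$ be a region with $\Delta\ge128n$, and let $h=\Delta/16$. By (S1),
\begin{equation}\label{eq:mass}
\mu(V)\le64h .
\end{equation}
A \emph{cut} of this region is a pair $(x,\rho)$ with $x\in P$ and an integer $\rho\in[h,3h)$. It produces the \emph{inner} region $(V\cap B(x,\rho),\Delta/2)$ and the \emph{outer} region $(V\setminus B(x,\rho),\Delta)$. Either may be empty. Thus a trial makes $q$ cuts, each applied to the outer region of the previous one.

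The cut \emph{opens} a cluster $T$ if $T\subseteq V$ and $T$ crosses $B(x,\rho)$. For given $(V,\Delta)$ and $x$, a radius $\rho$ is \emph{blocked} if $(x,\rho)$ opens some cluster.

\begin{observation}\label{obs:drop}
Fix $(V,\Delta)$ and $x$. Each cluster $T$ is opened by at most $\diam(T)$ radii. If $b$ of the radii in $[h,\rho]$ are blocked, then $\mu(V\setminus B(x,\rho))\le\mu(V)-b$.
\end{observation}

\begin{proof}
A radius that opens $T$ is an integer in $[\min_{p\in T}d(x,p),\,\max_{p\in T}d(x,p))$. This interval has integer endpoints and length at most $\diam(T)$. Consequently, the clusters opened by radii in $[h,\rho]$ have total diameter at least $b$. They all lie in $V$ and meet $B(x,\rho)$.
\end{proof}

We call $x$ \emph{light} for $(V,\Delta)$ if at most $h/2$ radii in $[h,2h)$ are blocked, and \emph{heavy} otherwise. A cut $(x,\rho)$ is \emph{good} if it is of one of the following two kinds.
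\begin{itemize}
\item \emph{Light cut:} $x$ is light, $\rho\in[h,2h)$, and $\rho$ is not blocked.
\item \emph{Heavy cut:} $x$ is heavy, $\rho\in[2h,3h)$, and
\begin{itemize}
\item[(H1)] the cut opens at most $256$ clusters;
\item[(H2)] $|d(x,p_T)-\rho|>h/(16K)$ for every cluster $T$ that crosses $V$.
\end{itemize}
\end{itemize}
A region is \emph{reachable} if it can be obtained from $(P,\Delta_0)$ by a sequence of good cuts, passing each time to the inner or to the outer region. These notions serve only the analysis; the algorithm never tests them. We need two more lemmas.

\begin{lemma}\label{lem:cross}
If $(V,\Delta')$ is reachable, then at most $K$ clusters cross $V$.
\end{lemma}

\begin{lemma}\label{lem:trial}
Let $(U,\Delta)$ be reachable, with $|U|\ge2$. In any one trial of $\Split(U,\Delta)$, all $q$ cuts are good with probability at least $\frac12g^{-4096}$.
\end{lemma}

\paragraph{Success probability.}
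Assuming these, we complete the proof of Lemma~\ref{lem:split}. Say that a call $\Split(U,\Delta)$ \emph{succeeds} if the sets added by it and its descendants include all nodes of a $\cT$-decomposition of $U$. We show by induction on the potential, which is a positive integer, that a call on a nonempty reachable region succeeds with probability at least $1/2$. For a singleton, it always succeeds.

Let $|U|\ge2$, and condition on an outcome of one trial's radii in which all cuts are good. Then all regions $(U_i,\Delta/2)$ and $(V_i,\Delta)$ are reachable. By Claim~\ref{cl:potential} and induction, the $\lceil g^2\rceil$ calls on any one region in Step~3(b) all fail with probability at most $2^{-g^2}$. There are at most $g^2$ such regions, and $g^22^{-g^2}\le1/4$ because $g^2\ge4$. So with probability at least $3/4$ we obtain $\cT$-decompositions of all nonempty sets among $U_1,\dots,U_q,V_q$.

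We join these trees along the partitions $V_{i-1}=U_i\cup V_i$, for $i=q,\dots,1$, skipping any partition with an empty side. By Lemma~\ref{lem:cross}, the result is a $\cT$-decomposition of $V_0=U$. By Lemma~\ref{lem:trial}, each trial therefore makes the call succeed with probability at least $\frac38g^{-4096}\ge g^{-4098}$. The trials are independent, so the call fails with probability at most $1/e<1/2$. Since $(P,\Delta_0)$ is reachable, Lemma~\ref{lem:split} follows. \qed

\subsection{Proof of Lemma~\ref{lem:cross}}

Fix a sequence of good cuts leading to $(V,\Delta')$. The scale of a cut is the scale of the region to which it is applied. It is a power of two and is at least $\Delta'$.

First, the sequence has at most $128$ heavy cuts of any one scale $\Delta=16h$. The cuts of this scale are consecutive, and after each of them, except possibly the last, we pass to the outer region. The mass never increases, and it starts at no more than $64h$ by~\eqref{eq:mass}. By Observation~\ref{obs:drop}, passing to the outer region of a heavy cut lowers it by more than $h/2$. This can happen at most $127$ times, which gives the bound. Light cuts open nothing, so by (H1) at most $128\cdot256=2^{15}$ clusters are opened at each scale.

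Next, every cluster $T$ that crosses $V$ is opened by exactly one cut of the sequence. This is the first cut after which the current set fails to contain $T$; the current set still meets $T$, because it contains $V$. From that cut on, $T$ crosses every set of the sequence.

By (S2), at most $\sigma$ clusters of diameter at least $\Delta'$ cross $V$. Call the remaining clusters that cross $V$ \emph{small}. If there are any, let $T$ be a small cluster that was opened earliest. At most $256$ clusters were opened by the same cut as $T$. Let $T'$ be a small cluster opened by a later cut $(x,\rho)$, of scale $\Delta$. This cut is heavy, and $T$ crosses the set to which it is applied.

Both $T$ and $T'$ meet $V$ and have diameter less than $\Delta'$, so every point of $T'$ is at distance less than $3\Delta'$ from $p_T$. Since $T'$ has points both inside and outside $B(x,\rho)$, we get $|d(x,p_T)-\rho|<3\Delta'$. Now (H2) gives $\Delta/(256K)<3\Delta'$, that is,
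\[
\Delta'\le\Delta<768K\Delta'.
\]
This leaves at most $11+\log K$ possible scales. The number of clusters crossing $V$ is therefore at most
\[
\sigma+256+2^{15}(11+\log K).
\]
We have $\sigma\le K/2$. Moreover, $256+2^{15}(11+\log y)\le y/2$ holds at $y=2^{22}$, and hence for all larger $y$. So the total is at most $K$. \qed

\subsection{Proof of Lemma~\ref{lem:trial}}

Let $z=1-\theta$. Since $\theta\le1/2$, we have $4^{-\theta}\le z\le e^{-\theta}$. Together with $\log g\le\lceil\log g\rceil\le2\log g$, this gives
\begin{equation}\label{eq:z}
z^{h/2}\le g^{-2}\qquad\text{and}\qquad z^h\ge g^{-16}.
\end{equation}
The idea is that the scan loses a factor $z$ for each blocked radius that it must pass, but every such radius also removes a unit of mass. The total loss is then governed by $\mu(U)$ rather than by the number of cuts.

\begin{claim}\label{cl:induct}
Let $0\le j\le q$. Condition on any outcome in which the first $q-j$ cuts of the trial are good, and let $V=V_{q-j}$. Then the remaining $j$ cuts are all good with probability at least $(1-g^{-2})^j\,z^{4\mu(V)}$.
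\end{claim}

\begin{proof}
We use induction on $j$; the case $j=0$ is trivial. Let $j\ge1$, let $x$ be the next center, and let $\pi(\rho)$ be the probability of drawing the radius $\rho$. By the induction hypothesis, it suffices to prove
\begin{equation}\label{eq:step}
\sum_{\rho:\ (x,\rho)\text{ is good}}\pi(\rho)\,z^{4\mu(V\setminus B(x,\rho))}\ \ge\ (1-g^{-2})\,z^{4\mu(V)} .
\end{equation}

\emph{Suppose that $x$ is light.} Let $u_1<\dots<u_m$ be the unblocked radii in $[h,2h)$, so $m\ge h/2$. Let $b_i$ be the number of blocked radii in $[h,u_i]$. Then $\pi(u_i)=\theta z^{i-1+b_i}$. By Observation~\ref{obs:drop}, the term of $u_i$ in~\eqref{eq:step} is at least
\[
\theta z^{i-1+b_i}\,z^{4\mu(V)-4b_i}\ \ge\ \theta z^{i-1}z^{4\mu(V)} .
\]
Since $\sum_{i=1}^m\theta z^{i-1}=1-z^m\ge1-g^{-2}$ by~\eqref{eq:z}, inequality~\eqref{eq:step} follows.

\emph{Suppose that $x$ is heavy.} By Observation~\ref{obs:drop} and~\eqref{eq:mass}, at most $64h/256=h/4$ radii in $[2h,3h)$ violate (H1). The region $(V,\Delta)$ is reachable, so by Lemma~\ref{lem:cross} at most $\min\{K,n\}$ clusters cross $V$. Each of them rules out at most $h/(8K)+1$ radii in (H2). Hence at most $h/8+n\le h/4$ radii violate (H2). This leaves at least $h/2$ good radii, each drawn with probability $z^h/h$. By Observation~\ref{obs:drop}, each of them lowers the mass by at least $h/2$. The left side of~\eqref{eq:step} is thus at least
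\[
\tfrac12z^h\,z^{4\mu(V)-2h}=\tfrac12z^{-h}\,z^{4\mu(V)}\ \ge\ z^{4\mu(V)},
\]
where we used $z^{-h}\ge g^4\ge2$.
\end{proof}

Apply Claim~\ref{cl:induct} with $j=q$. By~\eqref{eq:q}, $(1-g^{-2})^q\ge1-q/g^2\ge1/2$. By~\eqref{eq:mass} and~\eqref{eq:z}, $z^{4\mu(U)}\ge z^{256h}\ge g^{-4096}$. This proves the lemma. \qed

\subsection{Proof of Lemma~\ref{lem:dp}}

A \emph{label} is a pair $(c,\rho)$ with $c\in P$ and $\rho=d(c,p)$ for some $p\in P$. There are at most $n^2$ labels. A \emph{partial solution} on $U$ is a partition of $U$ into nonempty \emph{pieces}. Each piece carries a label $(c,\rho)$ such that it is contained in $B(c,\rho)$, and it is marked \emph{finished} or \emph{unfinished}. Finished pieces must be feasible, and at most $K$ pieces may be unfinished.

The \emph{value} of a partial solution is the sum of the label radii of its finished pieces. Its \emph{signature} consists of the number of finished pieces and the multiset of pairs (label, count vector) of the unfinished ones. There are $n^{O(\ell K)}$ signatures.

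We process the sets $U\in\cF$ in order of increasing size. For each signature, we store one partial solution of least value among those generated. For a singleton $U$, we generate all partial solutions. For a larger $U$, we go through every partition of $U$ into nonempty sets $U_1,U_2\in\cF$ and every pair of partial solutions stored for $U_1$ and $U_2$. We combine the pair in all ways of the following form.
\begin{enumerate}
\item Choose a matching between the unfinished pieces of the two sides in which matched pieces have the same label. Unite each matched pair.
\item Mark some of the resulting unfinished pieces as finished.
\end{enumerate}
Outcomes that are not partial solutions are discarded. Each side has at most $\min\{K,n\}$ unfinished pieces, so there are $n^{O(K)}$ combinations per pair, and the time bound follows. We return the entry for $P$ of least value that has no unfinished piece and at most $k$ finished ones. If there is none, we return $\{P\}$. In either case the output is a solution, and in the first case its cost is at most its value.

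Now suppose that $\cF$ contains all nodes of a $\cT$-decomposition of $P$. Label each $T\in\cT$ by an optimal center and the radius $r(T)$. Then $\cT$ induces a partial solution on each node $U$. Its finished pieces are the clusters inside $U$, and its unfinished pieces are the sets $T\cap U$ for the clusters $T$ crossing $U$. We claim that the table holds an entry for $U$ with the induced signature and with value at most $\sum_{T\subseteq U}r(T)$.

This is clear at the leaves. Let $U$ have children $U_1$ and $U_2$, and take their entries given by induction. Since the signatures agree, the unfinished pieces of the entry for $U_i$ correspond bijectively to the clusters $T$ crossing $U_i$, where the piece corresponding to $T$ has the label of $T$ and the count vector of $T\cap U_i$. Unite the pieces that correspond to the same cluster. The piece for $T$ then has the count vector of $T\cap U$. If $T\subseteq U$, the piece is therefore feasible, and we mark it as finished, which adds $r(T)$ to the value. The outcome has the induced signature and the claimed value. Taking $U=P$ proves the lemma. \qed

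\section{The Algorithm for Balanced and General Mergeable Constraints}\label{sec:merge}

We now prove Theorem~\ref{thm:merge}. The constraint is accessed only through its feasibility test.

\begin{tcolorbox}
\textbf{The Algorithm.}

\textbf{1.} Compute $\cF$ by running $\Split(P,\Delta_0)$.

\smallskip
\textbf{2.} List the following families of subsets of $P$.
\begin{itemize}
\item $\cD_0$: all unions of two, possibly equal, balls centered in $P$.
\item $\cD_1$: all sets obtained from some $B(A,s)$, with $A\in\cD_0$ and $s\ge0$, by subtracting at most $\sigma$ members of $\cD_0$.
\item $\cD_2$: all sets obtained from a member of $\cD_1$ by subtracting at most $\sigma+24$ members of $\cD_1$.
\item $\cG$: all nonempty sets obtained from a member of $\cF\cup\cD_2$ by subtracting at most $2K$ members of $\cD_2$.
\end{itemize}

\textbf{3.} For $G\in\cG$ in order of increasing size, and for $1\le j\le k$, let $\mathrm{val}(G,j)$ be the least of the following values, or $\infty$ if there is none:
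\begin{itemize}
\item $r(G)$, if $G$ is feasible;
\item $\mathrm{val}(G_1,i)+\mathrm{val}(G_2,j-i)$, for $1\le i<j$ and each partition of $G$ into $G_1,G_2\in\cG$.
\end{itemize}

\textbf{4.} Return the partition of $P$ that attains $\mathrm{val}(P,k)$.
\end{tcolorbox}

\begin{observation}\label{obs:time}
The algorithm returns a solution and runs in $n^{O(1/\eps^3)}$ time.
\end{observation}

\begin{proof}
A finite $\mathrm{val}(G,j)$ is the cost of a partition of $G$ into at most $j$ feasible sets. The value $\mathrm{val}(P,k)$ is finite because $P\in\cF$ is feasible. We have $|\cD_0|\le n^4$, and for each $A$ there are at most $n$ distinct sets $B(A,s)$. Hence $|\cD_1|=n^{O(1/\eps)}$, $|\cD_2|=n^{O(1/\eps^2)}$, and $|\cG|=n^{O(1/\eps^3)}$, and each family can be listed within its size bound.
\end{proof}

The cost is controlled by the next two lemmas.

\begin{lemma}\label{lem:two}
There is a reduced solution $\cA\subseteq\cD_0$ with $\cost(\cA)\le\frac43\OPT$.
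\end{lemma}

\begin{lemma}\label{lem:describe}
If $\cA\subseteq\cD_0$ is a reduced solution, then the sparse solution $\cT$ constructed from it in Section~\ref{sec:absorb} satisfies $\cT\subseteq\cD_2$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:merge}]
Lemmas~\ref{lem:sparse}, \ref{lem:two}, and~\ref{lem:describe} give a sparse solution $\cT\subseteq\cD_2$ of cost at most $\frac43(1+2\eps)\OPT$. By Lemma~\ref{lem:split}, with probability at least $1/2$ the family $\cF$ contains all nodes of a $\cT$-decomposition of $P$. Assume that it does.

Let $G$ be a union of $j$ clusters of $\cT$. Call $G$ \emph{solved} if it is empty, or if $G\in\cG$ and $\mathrm{val}(G,j)\le\sum_{T\subseteq G}r(T)$. Every cluster of $\cT$ is solved. By Step~3, a disjoint union of two solved sets is solved, provided that it belongs to $\cG\cup\{\emptyset\}$.

For a node $U$, let $U^\circ$ be the union of the clusters contained in $U$. It arises from $U$ by subtracting at most $K$ clusters. We show from the leaves upward that $U^\circ$ is solved. At a leaf, $U^\circ$ is empty or a single cluster. If $U$ has children $U_1$ and $U_2$, then $U^\circ$ is the disjoint union of $U_1^\circ$, $U_2^\circ$, and some clusters $T_1,\dots,T_m$ that cross $U_1$, where $m\le K$. For $0\le i\le m$, the set
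\[
U_1^\circ\cup U_2^\circ\cup T_1\cup\dots\cup T_i
\]
arises from $U$ by subtracting at most $2K$ clusters, and so it belongs to $\cG\cup\{\emptyset\}$. These sets are therefore solved one after another, and the last of them is $U^\circ$.

As $P^\circ=P$ and $\mathrm{val}(P,j)$ is nonincreasing in $j$, we get $\mathrm{val}(P,k)\le\cost(\cT)$. The theorem follows from Observation~\ref{obs:time} and Lemma~\ref{lem:round}, with $\alpha=\frac43(1+2\eps)\le2$, after rescaling $\eps$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:two}}

Join every two distinct points $u,v\in P$ by a segment of length $d(u,v)$, with different segments meeting only at endpoints. Let $\Gamma$ be the resulting space. Its shortest-path metric extends $d$, and we denote it by $d$ too. For $x\in\Gamma$ and $\rho\ge0$, put $Q(x,\rho)=\{p\in P:d(x,p)\le\rho\}$.

We call the pair $(x,\rho)$ \emph{admissible} in two cases. The first is that $x\in P$. The second is that $x$ is interior to a segment of length $\lambda$, at offset $s$ from one of its ends, and $\rho\ge\lambda+s$.

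\begin{claim}\label{cl:real}
If $(x,\rho)$ is admissible, then $Q(x,\rho)\in\cD_0$ and $r(Q(x,\rho))\le\frac43\rho$.
\end{claim}

\begin{proof}
This is immediate for $x\in P$. Otherwise, let $x$ lie on the segment $uv$ at offset $s$ from $u$, with $\rho\ge\lambda+s$. Every path from $x$ to $P$ passes through $u$ or $v$, so $Q(x,\rho)=B(u,\rho-s)\cup B(v,\rho-\lambda+s)$. The nearer of $u$ and $v$ is at distance
\[
\min\{s,\lambda-s\}\le\frac{2s+(\lambda-s)}3\le\frac\rho3
\]
from $x$, and we use it as the center.
\end{proof}

\begin{claim}\label{cl:union}
If $(x_1,\rho_1)$ and $(x_2,\rho_2)$ are admissible and $Q(x_1,\rho_1)\cap Q(x_2,\rho_2)\ne\emptyset$, then there is an admissible pair $(x,\rho_1+\rho_2)$ such that $Q(x,\rho_1+\rho_2)$ contains both sets.
\end{claim}

\begin{proof}
Let $p$ be a common point, and assume $\rho_1\ge\rho_2$. If $d(x_1,p)\le\rho_2$, then $p$ is within $\rho_2$ of both $x_1$ and $x_2$, and $x=p$ works. Otherwise, let $x$ be the point at distance $\rho_2$ from $x_1$ on a shortest path from $x_1$ to $p$. Then $d(x,x_1)=\rho_2$ and $d(x,x_2)\le(\rho_1-\rho_2)+\rho_2=\rho_1$, which gives both containments.

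It remains to check admissibility when $x\notin P$. Suppose that the portion of the path from $x_1$ to $x$ contains no point of $P$. Then $x_1$ and $x$ are interior to the same segment. The offset from either end has grown by at most $\rho_2$, while the radius has grown by exactly $\rho_2$, so admissibility is inherited. Otherwise, let $u$ be the last point of $P$ on that portion. The path ends in $P$, so it traverses the whole segment that starts at $u$ and contains $x$. This segment has length $\lambda\le d(x_1,p)\le\rho_1$, and $x$ has offset $s\le\rho_2$ from $u$. Thus $\lambda+s\le\rho_1+\rho_2$.
\end{proof}

We maintain a solution in which each cluster $A$ has an admissible pair $(x_A,\rho_A)$ with $A\subseteq Q(x_A,\rho_A)$. We start from an optimal solution with its centers and radii, and apply the following rules for as long as possible.
\begin{enumerate}
\item If the sets $Q(x_A,\rho_A)$ of two clusters intersect, merge the two clusters and use the pair from Claim~\ref{cl:union}.
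\item If a set $V\subseteq P$ contains at least two clusters and $\sum_{A\subseteq V}\rho_A>\diam(V)$, merge the clusters contained in $V$ and use the pair $(v,\diam(V))$ for some $v\in V$.
\end{enumerate}
Each rule reduces the number of clusters, and neither increases $\sum_A\rho_A$. So the process ends with a solution $\cA$ satisfying $\sum_A\rho_A\le\OPT$.

At the end, the sets $Q(x_A,\rho_A)$ are pairwise disjoint. The clusters cover $P$, so $A=Q(x_A,\rho_A)$ for every $A\in\cA$. By Claim~\ref{cl:real}, $\cA\subseteq\cD_0$ and $\cost(\cA)\le\frac43\OPT$. If $V$ contains at least two clusters, then $\mu_\cA(V)\le2\sum_{A\subseteq V}\rho_A\le2\diam(V)$, because Rule~2 does not apply. If it contains at most one, then $\mu_\cA(V)\le\diam(V)$. Hence $\cA$ is reduced. \qed

\subsection{Proof of Lemma~\ref{lem:describe}}

We use the notation of Section~\ref{sec:absorb}. For a leader $A$, let $Z_A$ be the set $B(A,s_A)$ with the clusters close to $A$ subtracted. There are fewer than $\sigma$ of these, so $Z_A\in\cD_1$. We claim that
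\begin{equation}\label{eq:sandwich}
A^+\ \subseteq\ Z_A\ \subseteq\ A^+\cup\bigcup_{\text{leaders }E\text{ before }A}E^+ .
\end{equation}
The first inclusion holds because close clusters are not absorbed. For the second, consider a cluster $C$ that meets $B(A,s_A)$ and is still available after the round of $A$. Then $s_A<f(C)\le s_A+\diam(C)$. So $C$ is close to $A$, and it has been subtracted.

If $D=\diam(A)$ is zero, then $A^+=A=B(A,0)\in\cD_2$. Assume $D>0$, and let $L$ be the set of leaders $E$ before $A$ for which $E^+$ meets $Z_A$. By~\eqref{eq:sandwich} applied to $E$, the set $Z_E$ contains $E^+$ and is disjoint from $A^+$. Hence
\[
A^+=Z_A\setminus\bigcup_{E\in L}Z_E .
\]
It remains to show that $|L|\le\sigma+24$. We have $\diam(Z_A)\le2D$, and $\diam(E^+)\ge\diam(E)\ge D$ for all $E\in L$. By (S2), at most $\sigma$ of these clusters $E^+$ have diameter at least $2D$. The union of the others has diameter at most $6D$, so by (S1) there are at most $24$ of them. \qed

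\subsection{Proof of Theorem~\ref{thm:hard}}

We reduce from \textsc{Set Splitting}. Given a finite set $E$ and nonempty subsets $S_1,\dots,S_m$ with $m\ge1$, it asks whether $E$ can be partitioned into two sets that both meet every $S_j$. This problem is NP-complete~\cite[Problem SP4]{GJ}.

Let $P=E\cup\{a,a',b,b'\}$ and $k=2$. Join $a$ to $a'$ and to every point of $E$ by edges of length $2$. Join $b$ to $b'$ and to every point of $E$ by edges of length $1$. Let $d$ be the shortest-path metric. The groups are $S_1,\dots,S_m$, and each must make up at least a $1/n$ fraction of every cluster. Equivalently, a cluster is feasible if and only if it meets every $S_j$. This constraint is mergeable.

If $(E_1,E_2)$ is a splitting, then $E_1\cup\{a,a'\}$ and $E_2\cup\{b,b'\}$ form a solution of cost at most $2+1=3$. Conversely, any solution with two clusters induces a splitting of $E$. So if there is no splitting, the only solution is $\{P\}$. We have $d(a,b')=4$ and $d(a',b')=6$, and every point other than $a$ and $a'$ is at distance at least $4$ from $a'$. Thus $r(P)\ge4$. It is therefore NP-hard to distinguish $\OPT\le3$ from $\OPT\ge4$. \qed

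\section{Conclusion and Open Questions}\label{sec:open}

We have shown that $(t,k)$-fair sum-of-radii has a randomized PTAS in general metrics. The same holds for the unconstrained problem and for the balanced and representational versions with a constant number of groups. For general mergeable constraints, $4/3$ is the threshold for randomized polynomial time unless $\mathrm{NP}=\mathrm{RP}$.

The exponents in our running times are very large, and we made no attempt to reduce them. Some dependence of the exponent on $\eps$ is to be expected. Gadekar~\cite{Gad} showed that unconstrained sum-of-radii has no $(1+\eps)$-approximation in time $f(k,\eps)\,n^{O(1)}$ unless $\mathrm{FPT}=\mathrm{W}[2]$. This carries over to the $(t,k)$-fair problem, by replacing each point with a coincident red and blue pair.

Two questions remain. First, can the procedure $\Split$ be derandomized? It is the only place where we use randomness. Second, does balanced clustering with an unbounded number of disjoint groups have a PTAS? Theorem~\ref{thm:hard} uses overlapping groups and does not rule this out.

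\end{document}
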